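\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Def}{\mathbf{Def}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pto}{\rightharpoonup}

\title{Regularizable Partial Maps and\\ Analytic Approximation in O-minimal Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We apply the algebra of partial smooth maps to a problem in tame geometry. The outcome is that the Efroymson--Shiota approximation theorem holds, to every finite order, in every o-minimal structure on the real field with $C^\infty$ cell decomposition. For polynomially bounded structures in general, and for globally subanalytic functions in particular, this was known only to first order. We also show that the approximations can be chosen analytic whenever the structure has analytic cell decomposition, and equivariant whenever the given map is equivariant under a compact linear group.
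\end{abstract}

\tableofcontents

\section{Introduction}

Whitney \cite{Wh} showed that a $C^p$ function on an open subset of $\R^n$ can be approximated, together with its derivatives, by an analytic function, with an error that decays as fast as one likes at the boundary. His construction uses integrals and infinite sums, so it does not preserve the property of being semialgebraic. That semialgebraic functions nonetheless have semialgebraic analytic approximations is a theorem of Efroymson \cite{Ef} for $p=0$, and of Shiota \cite{Sh} for all finite $p$. It is a basic tool in the study of Nash manifolds, because it lets one make a construction with $C^p$ partitions of unity and then render the result analytic.

One would like the same tool in other o-minimal structures. The natural setting is a structure with $C^\infty$ cell decomposition, in which every definable function is piecewise $C^\infty$. The problem is then the following. Given a definable $C^p$ map $f$ on a definable open set $V$, and a positive continuous definable function $\eps$ on $V$, is there a definable $C^\infty$ map $g$ on $V$ with
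\[
 |\partial^\alpha g(x)-\partial^\alpha f(x)|<\eps(x)\qquad (x\in V,\ |\alpha|\le p)\,?
\]
Fischer \cite{Fi} proved that there is when the exponential function is definable. All other structures are polynomially bounded \cite{Mi}, and have no definable $C^\infty$ bump functions. For these, A.~Valette and G.~Valette \cite{VV} gave a positive answer when $p\le 1$. The case $p\ge 2$ was left open, even for globally subanalytic functions; see the discussion in \cite[Section 6]{KPV}.

We show that the answer is positive for every $p$ (Theorem \ref{main}). If the structure has analytic cell decomposition, then $g$ can be chosen analytic. This applies to $\R_{\rm an}$, and also to $\R_{\exp}$ and $\R_{\rm an,exp}$, where Fischer's theorem provides $C^\infty$ approximations. If $f$ is equivariant under a compact linear group, then $g$ can be chosen equivariant as well.

The approach comes from the differential restriction categories of Cockett, Cruttwell and Gallagher \cite{CCG}. Their idea is to treat smooth maps with open domains as the arrows of one category, so that domains are calculated along with the maps. They present partial maps as fractions which remember their denominators, assemble partial maps by joins, and show that differentiation extends to joins and to germs along locally closed sets. We use these constructions to replace partitions of unity. Call a partial map \emph{regularizable} if it is the value at $t=0$ of a definable $C^p$ family which is smooth and \emph{everywhere defined} for $t\ne0$. Regularizable maps compose, with no estimates needed. Each of them turns out to be a fraction of total ones, and so they have joins. Joins in turn reduce the regularization of an arbitrary map to that of its germs along the strata of a stratification.

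Section \ref{review} recalls what we need about definable sets and partial maps. Section \ref{reg} introduces regularizable maps and constructs their joins. Section \ref{germs} treats germs, and proves that every definable $C^p$ partial map is regularizable; the approximation theorem follows. Section \ref{apps} gives applications to manifolds, to Whitney's extension theorem, and to the distance function.

Several of our ingredients have a history. Smoothing $|y|$ to $\sqrt{y^2+t^2}$ is a classical device in Nash geometry \cite{Mo,Ef,Sh}. Extending a definable function across a boundary, after multiplying it by a very flat factor, is a technique of van den Dries and Miller \cite{DM96}. Subtracting a Taylor polynomial along a stratum and cutting off the remainder is familiar from \cite{Sh,Es,KP}. What we add is the class of regularizable partial maps and its closure under joins. This removes the need to control several strata at once. In particular, we use none of the earlier definable approximation theorems, and we make no distinction between polynomially bounded and exponential structures.

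There are also related results with other aims. Escribano \cite{Es} approximates definable $C^p$ maps by $C^q$ maps, for finite $q$, in any o-minimal structure, and Kawakami \cite{Ka} studies the equivariant form of that problem. Nguyen, Valette and Valette \cite{NVV} approximate maps which are Lipschitz for the inner metric. We know of no earlier version of our equivariant theorem for infinite groups, even in the semialgebraic case.

\section{Definable partial maps review}\label{review}

This section fixes the setting and collects some elementary tools.

\subsection{Cells}

Fix an o-minimal expansion of the real field; ``definable'' always allows parameters. We use the following standard facts \cite{vdD}: definable choice, the monotonicity theorem, and the inequality $\dim(\operatorname{cl}Y\setminus Y)<\dim Y$ for nonempty definable $Y$. By the last of these, a definable subset of $Y$ with empty interior in $Y$ has smaller dimension than $Y$.

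Fix also $r\in\{\infty,\omega\}$. Throughout, {\bf smooth} means $C^r$; thus it means real analytic when $r=\omega$. A {\bf smooth cell} is a cell whose defining functions are all smooth. It is a smooth submanifold, and after a permutation of the coordinates it is the graph of a smooth definable map over an open smooth cell. Our standing hypothesis is {\bf smooth cell decomposition}:
\begin{quote}
Given a definable set $Y$ and finitely many definable functions on it, $Y$ can be partitioned into finitely many smooth cells, on each of which these functions are smooth.
\end{quote}
This holds with $r=\omega$ for the semialgebraic sets, $\R_{\rm an}$, $\R_{\exp}$ and $\R_{\rm an,exp}$ \cite{DM94,DM96}. It holds with $r=\infty$ for the quasianalytic Denjoy--Carleman structures of \cite{RSW}.

\begin{lemma}\label{generic}
Given finitely many definable functions on a nonempty definable set $Y$, there are finitely many smooth cells $C_j\subseteq Y$, open in $Y$, on which the functions are smooth, with $\dim(Y\setminus\bigcup_jC_j)<\dim Y$.
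\end{lemma}

\begin{proof}
Take a partition as in the hypothesis, and remove from each cell the closures of the others. The points removed lie in the frontiers of cells, so they form a set of dimension less than $\dim Y$. What remains of each cell is open in $Y$. Partition it again into smooth cells, and keep those of dimension $\dim Y$. Each of these is a submanifold of full dimension in the original cell, so it is open in that cell, and hence in $Y$.
\end{proof}

\subsection{Restriction structure}

Fix an integer $p\ge0$. Let $\Def_p$ be the category whose objects are the spaces $\R^n$, and whose arrows $f:\R^n\pto\R^k$ are the definable $C^p$ maps on definable open sets $\dom f\subseteq\R^n$. We call these {\bf partial maps}, and call $f$ {\bf total} if $\dom f=\R^n$. The composite $g\circ f$ has domain $f^{-1}(\dom g)$. A pairing $\langle f,g\rangle$, and likewise a sum or product, has domain $\dom f\cap\dom g$. Two parallel arrows are {\bf compatible} if they agree where both are defined, and then their {\bf join} $f\vee g$ is their common extension to $\dom f\cup\dom g$.

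Taking $\overline f$ to be the identity on $\dom f$ makes $\Def_p$ a cartesian restriction category \cite{CL,CCG}. Its smooth arrows, with $D[f](v,x)=df_x(v)$, form a differential restriction category. The concrete descriptions above are all that the reader will need.

For a $C^p$ map $f$, write
\[
 |f|_p(x)=\max_{|\alpha|\le p}|\partial^\alpha f(x)|,
\]
and say that $f$ is {\bf $p$-flat} at the points where this vanishes. The {\bf $p$-jet} of $f$ at $x$ is the list of these derivatives. We will often extend maps by zero, using the following standard form of Hestenes' lemma.

\begin{lemma}\label{zero}
Let $S$ be closed in an open set $T\subseteq\R^n$, and let $h$ be $C^p$ on $T\setminus S$. If $|h|_p(x)\to0$ whenever $x$ tends to a point of $S$, then the extension of $h$ by zero is $C^p$ on $T$ and $p$-flat on $S$.
\end{lemma}

\begin{proof}
Each $\partial^\alpha h$ with $|\alpha|\le p$ extends continuously by zero. Let $|\alpha|<p$, let $a\in S$, and let $x\notin S$ be near $a$. Apply the mean value inequality on the segment from $x$ towards $a$, up to its first point in $S$. This gives $\partial^\alpha h(x)=o(|x-a|)$, so the extension of $\partial^\alpha h$ has derivative zero at $a$.
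\end{proof}

\subsection{Small functions}

We need a supply of positive smooth functions which are small together with their derivatives. First we record how continuous error bounds are obtained.

\begin{lemma}\label{nbhd}
Let $X$ be definable, and let $O$ be a definable open subset of $X\times\R^L$ containing $X\times\{0\}$. There is a positive continuous definable $\delta$ on $X$ such that $(x,\xi)\in O$ whenever $\max_i|\xi_i|<\delta(x)$.
\end{lemma}

\begin{proof}
Take the minimum of $1$ and the distance, in the maximum norm, from $(x,0)$ to $(X\times\R^L)\setminus O$.
\end{proof}

\begin{definition}
A {\bf gauge} on a definable open set $W$ is a definable $C^p$ function $\gamma:W\to(0,1]$ such that $\{\gamma\ge y\}$ is compact for every $y>0$.
\end{definition}

For example, $1/(1+|x|^2)$ is a smooth gauge on $\R^n$.

\begin{lemma}\label{small}
Let $\gamma$ be a gauge on $W$, and let $\eps:W\to(0,\infty)$ be definable and bounded away from zero on compact sets. There is a smooth definable $\lambda:(0,\infty)\to(0,\infty)$ with $|\lambda\circ\gamma|_p<\eps$ on $W$.
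\end{lemma}

\begin{proof}
By the chain rule there is a continuous definable $K\ge1$ on $W$, independent of $\lambda$, such that
\[
 |\lambda\circ\gamma|_p(x)\le K(x)\max_{j\le p}|\lambda^{(j)}(\gamma(x))|.
\]
For $y>0$ put
\[
 \mu(y)=\inf\big(\{y^{p+1}\}\cup\{\eps(x)/K(x):\gamma(x)\ge y\}\big).
\]
This function is definable, positive and nondecreasing. It is smooth on some interval $(0,2c)$, and $\mu(y)=o(y^p)$ as $y\to0$. Definable functions of one variable have one-sided limits in $[-\infty,\infty]$, so l'H\^opital's rule gives successively $\mu^{(j)}(y)=o(y^{p-j})$ for $j\le p$.

It follows that $\nu(y)=\mu(cy/(c+y))$ is positive and smooth on $(0,\infty)$, that its derivatives of orders $0,\dots,p$ are bounded, and that $\nu\le\mu$. In a derivative of $\nu^{p+1}$ of order at most $p$, every term has an undifferentiated factor $\nu$. These derivatives are therefore bounded by $C\mu$ for some constant $C$. Take $\lambda=\nu^{p+1}/(2C)$.
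\end{proof}

\section{Regularizable maps}\label{reg}

An analytic approximation on one open set is of little use on another, since it need not be defined there and cannot be cut off. For this reason we ask for approximating maps which are defined everywhere, and we put no condition on their limit outside the domain of interest.

\subsection{Definition and first properties}

Write $\R^*=\R\setminus\{0\}$ and $y_+=\max(y,0)$.

\begin{definition}
A {\bf regularization} of a partial map $f:\R^n\pto\R^k$ is an arrow $F:\R^n\times\R\pto\R^k$ of $\Def_p$ such that
\begin{enumerate}[{\bf [Reg.1]}]
\item $\dom F=(\dom f\times\R)\cup(\R^n\times\R^*)$;
\item $F$ is smooth on $\R^n\times\R^*$;
\item $F(x,0)=f(x)$ for $x\in\dom f$.
\end{enumerate}
If such an $F$ exists, $f$ is {\bf regularizable}.
\end{definition}

\begin{proposition}\label{closure}
\begin{enumerate}[(i)]
\item Total smooth definable maps are regularizable.
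\item Regularizable maps are closed under composition, pairing, and restriction to definable open sets.
\item The functions $1/y$, with domain $\R^*$, and $y_+^{p+1}$, with domain $\R$, are regularizable.
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}[(i)]
\item Take $F(x,t)=f(x)$.
\item Let $F$ and $F'$ regularize $f$ and $f'$. The map $F'(F(x,t),t)$ is defined and smooth whenever $t\ne0$. At $t=0$ it is defined exactly when $x\in\dom(f'\circ f)$, and there it equals $f'(f(x))$. So it regularizes $f'\circ f$. For a pairing use $\langle F,F'\rangle$, and for a restriction restrict $F$.
\item Use
\[
 \frac{y}{y^2+t^2}\qquad\text{and}\qquad\Big(\frac{y+\sqrt{y^2+t^2}}{2}\Big)^{p+1}.
\]
The second is smooth away from the origin and positively homogeneous of degree $p+1$, so it is $C^p$ by Lemma \ref{zero}.\qedhere
\end{enumerate}
\end{proof}

Thus the regularizable maps form a cartesian restriction subcategory of $\Def_p$, closed under sums, products and quotients. Our aim is to show that it is all of $\Def_p$.

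\subsection{Fractions}

In the rational function categories of \cite[Section 4]{CCG}, the domain of a map is recorded by the elements that have been inverted. We now give regularizable maps a presentation of this kind.

\begin{definition}
An open set is {\bf principal} if it is $\{\varphi\ne0\}$ for some total regularizable function $\varphi$.
\end{definition}

\begin{proposition}\label{fraction}
Let $f$ be regularizable, with principal domain $U$. There are a total regularizable map $a$ and a total regularizable function $b$, both zero outside $U$, such that $b>0$ and $a=bf$ on $U$. In particular $f=a/b$ as partial maps.
\end{proposition}

\begin{proof}
Let $U=\{\varphi\ne0\}$, and let $\Phi$ and $F$ regularize $\varphi$ and $f$. Put
\[
 \Psi=\Phi^2+t^2,\qquad \gamma=\frac{\Psi}{(1+\Psi+|x|^2)^2}.
\]
The function $\gamma$ is $C^p$ on $\R^{n+1}$, is smooth for $t\ne0$, and tends to zero at infinity. By {\bf [Reg.1]}, it is positive exactly on $\dom F$. So it is a gauge on $\dom F$, and Lemma \ref{small} gives $B=\lambda\circ\gamma$ with
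\[
 |B|_p<\frac{\gamma}{1+|F|_p}\quad\text{on }\dom F.
\]
The Leibniz rule gives $|BF|_p\le2^p\gamma$. By Lemma \ref{zero}, $B$ and $BF$ extend by zero to total $C^p$ maps. Both are smooth for $t\ne0$. Let $b$ and $a$ be their restrictions to $t=0$.
\end{proof}

The categories of rational functions in \cite{CCG} need not have joins. Here the denominators are nonnegative, and so joins can be written down.

\begin{corollary}\label{mediant}
\begin{enumerate}[(i)]
\item The join of two compatible regularizable maps with principal domains is regularizable, and its domain is principal.
\item If $f$ is a regularizable function with principal domain, then $\{f>0\}$ is principal.
\end{enumerate}
\end{corollary}

\begin{proof}
\begin{enumerate}[(i)]
\item Write $f_i=a_i/b_i$ as in Proposition \ref{fraction}. The union of the two domains is $\{b_1+b_2\ne0\}$, and $a_i=b_i\cdot(f_1\vee f_2)$ on all of this union. Hence
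\[
 f_1\vee f_2=\frac{a_1+a_2}{b_1+b_2}.
\]
\item With $f=a/b$ as before, $\{f>0\}=\{a_+^{p+1}\ne0\}$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Charts and joins}

To remove the word ``principal'', we cover an arbitrary open set by sets of a special form.

\begin{definition}
A {\bf chart} is a principal open set $T\subseteq\R^n$ with a smooth definable diffeomorphism $u:T\to\R^n$ which is regularizable.
\end{definition}

Any smooth definable map $f$ on a chart is regularizable, since $f=(f\circ u^{-1})\circ u$ and $f\circ u^{-1}$ is total.

\begin{lemma}\label{charts}
\begin{enumerate}[(i)]
\item Every open smooth cell is a chart.
\item Let $C$ be a smooth cell of dimension $d$ in a definable open set $U\subseteq\R^n$. There is a chart $(T,u)$ with $C\subseteq T\subseteq U$ and $u(C)=\R^d\times\{0\}$. In particular, there is a smooth definable retraction $T\to C$.
\end{enumerate}
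\end{lemma}

\begin{proof}
\begin{enumerate}[(i)]
\item We use induction on the dimension, starting from $\R^0$. Let the cell be
\[
 \{(x,y):x\in E,\ a(x)<y<b(x)\},
\]
where $(E,u)$ is a chart. The set $E\times\R$ is principal, and $a$ and $b$ are regularizable when they are finite. So the cell is principal by Corollary \ref{mediant}(ii). Consider
\[
 (x,y)\mapsto\Big(u(x),\ y-\frac1{y-a(x)}+\frac1{b(x)-y}\Big),
\]
where a fraction is omitted if its wall is infinite. This map is regularizable by Proposition \ref{closure}. Its last coordinate has positive derivative in $y$, and maps $(a(x),b(x))$ onto $\R$. Hence it is a smooth diffeomorphism.

\item After permuting coordinates, $C$ is the graph of a smooth definable map $h$ over an open smooth cell $E\subseteq\R^d$. Let $(E,v)$ be a chart. On $E\times\R^{n-d}$ we have the regularizable coordinates $z=v(x)$ and $w=y-h(x)$, in which $C$ is $\R^d\times\{0\}$. By Lemmas \ref{nbhd} and \ref{small}, there is a positive smooth definable $\eta$ on $\R^d$ such that
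\[
 T=\{\eta(z)^2-|w|^2>0\}\subseteq U.
\]
This set is principal by Corollary \ref{mediant}(ii). The map
\[
 u=\Big(z,\ \frac{w}{\eta(z)^2-|w|^2}\Big)
\]
is a regularizable smooth diffeomorphism of $T$ onto $\R^n$, as required.\qedhere
\end{enumerate}
\end{proof}

\begin{theorem}\label{joins}
\begin{enumerate}[(i)]
\item Every definable open set is principal.
\item Regularizable maps are closed under finite compatible joins.
\item Every smooth partial map is regularizable.
\item Every definable open set has a smooth gauge.
\end{enumerate}
\end{theorem}

\begin{proof}
By cell decomposition and Lemma \ref{charts}(ii), every definable open set is a finite union of charts. Parts (i), (ii) and (iii) now follow from Corollary \ref{mediant}(i).

Part (iv) does not depend on $p$, so we may take $p=1$. Write the open set as $U=\{\varphi\ne0\}$, and let $\Phi$ regularize $\varphi$. By Lemma \ref{small}, there is a positive smooth definable $c$ on $\R^n$ with
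\[
 c(x)\max_{0\le t\le1}\big(\Phi^2+|\partial_t(\Phi^2)|\big)(x,t)\le\tfrac12 .
\]
The function $t\mapsto t-c(x)\Phi(x,t)^2$ has derivative at least $\frac12$ on $[0,1]$. It is nonpositive at $0$ and positive at $1$, so it has a unique zero $\zeta(x)\in[0,1)$. The function $\zeta$ is definable. It is continuous, being bounded with closed graph, and it is positive exactly on $U$. As $\Phi$ is smooth for $t\ne0$, the implicit function theorem shows that $\zeta$ is smooth on $U$. Thus $\zeta(x)/(1+|x|^2)$ is a smooth gauge on $U$.
\end{proof}

\subsection{Equivariant maps}

These constructions respect symmetry. From now on, $G$ is a compact Lie group acting continuously and orthogonally on the spaces in question. It acts trivially on parameters such as $t$.

We use the classical finiteness theorems of invariant theory \cite[Chapter XII]{GSS}. The algebra of invariant polynomials on $\R^n$ has finitely many generators $\sigma_1,\dots,\sigma_N$, and the module of equivariant polynomial maps $\R^n\to\R^k$ over this algebra has finitely many generators $q_1,\dots,q_m$. The fibres of $\sigma=(\sigma_1,\dots,\sigma_N)$ are the orbits. Moreover $\sigma$ is proper, since $|x|^2$ is a polynomial in $\sigma$. A reader interested only in the trivial group may take $\sigma$ to be the identity and the $q_i$ to be the standard basis.

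\begin{definition}
An equivariant partial map with invariant domain is {\bf $G$-regularizable} if it has an equivariant regularization.
\end{definition}

\begin{proposition}\label{equivariant}
\begin{enumerate}[(i)]
\item The $G$-regularizable maps include the total smooth definable equivariant maps, and the regularizable maps between spaces with trivial action. They are closed under composition, pairing, and restriction to invariant definable open sets.
\item Every invariant definable open set $U$ is $\sigma^{-1}(U')$ for a definable open $U'\subseteq\R^N$, and has an invariant smooth gauge.
\item The $G$-regularizable maps are closed under finite compatible joins.
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}[(i)]
\item The formulas in the proof of Proposition \ref{closure} preserve equivariance.
\item Take $U'=\R^N\setminus\sigma(\R^n\setminus U)$, which is open because $\sigma$ is proper. For the same reason, if $\gamma$ is a smooth gauge on $U'$, then $\gamma\circ\sigma$ is one on $U$.
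\item By (ii) and Theorem \ref{joins}(i), each of the domains is $\{\varphi\circ\sigma\ne0\}$ for some total regularizable $\varphi$. The function $\varphi\circ\sigma$ has the invariant regularization $\Phi(\sigma(x),t)$. With this choice, the function $B$ in the proof of Proposition \ref{fraction} is invariant, so $a$ and $b$ are $G$-regularizable. Now use the formula of Corollary \ref{mediant}(i).\qedhere
\end{enumerate}
\end{proof}

\section{Germs and differential structure}\label{germs}

Suppose that $f$ is known to be regularizable outside a closed set $Z$. Since we have joins, we can shrink $Z$ by regularizing $f$ on any definable neighbourhood of an open part $S$ of $Z$, however thin that neighbourhood is. Only the germ of $f$ along $S$ matters, as in the classical completion of \cite[Section 6]{CCG}. We will split this germ into a smooth part and a flat part.

\subsection{Substituting for the parameter}

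We first turn regularizations into approximations, and deduce that regularizability passes to limits.

\begin{proposition}\label{subst}
\begin{enumerate}[(i)]
\item Let $f$ be $G$-regularizable with domain $V$, and let $\eps$ be a positive continuous definable function on $V$. There is a smooth definable equivariant map $g$ on $V$ with $|g-f|_p<\eps$.
\item Let $T\subseteq\R^n$ be an invariant definable open set, and let $H$ be a definable equivariant $C^p$ map on $T\times\R$. If $H$ is $G$-regularizable on $T\times\R^*$, then $H(\cdot,0)$ is $G$-regularizable.
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}[(i)]
\item Let $F$ be an equivariant regularization of $f$. For a $C^p$ function $\eta$, write $F_\eta(x)=F(x,\eta(x))$. By the chain rule, the $p$-jet of $F_\eta$ at $x\in V$ is a continuous definable function of $x$ and the $p$-jet of $\eta$ at $x$. When the latter is zero, the value is the $p$-jet of $f$. Lemma \ref{nbhd} therefore gives a positive continuous definable $\delta$ on $V$ such that, at each $x\in V$,
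\begin{equation}\label{jets}
 |\eta|_p(x)<\delta(x)\quad\Longrightarrow\quad|F_\eta-f|_p(x)<\eps(x).
\end{equation}
Apply Lemma \ref{small} to an invariant smooth gauge on $V$. We get a positive invariant smooth definable $\eta$ with $|\eta|_p<\delta$. Then $g=F_\eta$ is smooth by {\bf [Reg.2]}, and has the required properties.

\item Let $F(x,s,t)$ be an equivariant regularization of $H$ on $T\times\R^*$. Choose $\delta$ on $T\times\R^*$ as in \eqref{jets}, for $\eps(x,s)=|s|$. The set
\[
 A=\{(x,s):s\ne0,\ \dist(x,\R^n\setminus T)\ge|s|\}
\]
lies in $T\times\R^*$ and is closed in $W=\R^n\times\R^*$. So the function equal to $\delta$ on $A$ and to $1$ elsewhere is bounded away from zero on compact subsets of $W$. Lemma \ref{small} gives a positive invariant smooth definable $\eta$ on $W$ with $|\eta|_p<\delta$ on $A$.

The map $F_\eta$ is smooth and equivariant on all of $W$, and $|F_\eta-H|_p<|s|$ on $A$. Near any point of $T\times\{0\}$, all points with $s\ne0$ belong to $A$. By Lemma \ref{zero}, $F_\eta-H$ extends by zero to a $C^p$ map on $T\times\R$. Thus $F_\eta$, extended by $H$ on $T\times\{0\}$, regularizes $H(\cdot,0)$.\qedhere
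\end{enumerate}
\end{proof}

\subsection{Flat germs}

A map which is flat on $S$ is a limit of maps which vanish near $S$. To use this we need a substitute for the squared distance to $S$.

\begin{definition}
Let $S$ be an invariant definable set, closed in an invariant definable open set $T$. A {\bf quadratic equation} for $S$ in $T$ is a smooth invariant $G$-regularizable function $\rho\ge0$ on $T$, with zero set $S$, such that near each point of $S$ we have $\rho\ge c\dist(\cdot,S)^2$ for some $c>0$.
\end{definition}

\begin{lemma}\label{flat}
Suppose that $S$ has a quadratic equation in $T$. Let $h$ be a definable equivariant $C^p$ map on $T$ which is $p$-flat on $S$. If $h$ is $G$-regularizable on $T\setminus S$, then it is $G$-regularizable on $T$.
\end{lemma}

\begin{proof}
Let $\rho$ be the quadratic equation, put $\chi(y)=(1-y)_+^{p+1}$, and define $H$ on $T\times\R$ by
\[
 H(x,s)=\begin{cases}\chi\big(s^2/\rho(x)\big)\,h(x)&x\notin S,\\ 0&x\in S.\end{cases}
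\]
Then $H(\cdot,0)=h$. By Proposition \ref{equivariant}(i), $H$ is $G$-regularizable on $(T\setminus S)\times\R$. It is zero on the invariant open set $\{\rho(x)<s^2\}$. These two sets cover $T\times\R^*$, so by taking a join we see that $H$ is $G$-regularizable on $T\times\R^*$. In view of Proposition \ref{subst}(ii), it remains to show that $H$ is $C^p$.

Let $x\notin S$ tend to a point of $S$, and put $d=\dist(x,S)$. Since $\rho\ge0$, both $\rho$ and its first derivatives vanish on $S$. Hence $\partial^\alpha\rho=O(d^{2-|\alpha|})$ for each $\alpha$, and the lower bound on $\rho$ gives
\[
 \partial^\alpha(1/\rho)=O(d^{-2-|\alpha|}).
\]
Where $s^2\le\rho(x)$ we have $|s|=O(d)$, so there the derivatives of $s^2/\rho$ of order $j$ in $(x,s)$ are $O(d^{-j})$. Elsewhere $\chi(s^2/\rho)$ vanishes. Thus the derivatives of $\chi(s^2/\rho)$ of order $j\le p$ are $O(d^{-j})$, uniformly in $s$.

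On the other hand, Taylor's theorem at a point of $S$ nearest to $x$ gives $\partial^\alpha h(x)=o(d^{p-|\alpha|})$ for $|\alpha|\le p$. By the Leibniz rule $|H|_p(x,s)\to0$ uniformly in $s$, and Lemma \ref{zero} applies.
\end{proof}

\subsection{Generic germs}

We next show that, along most of a definable set, a map differs from a smooth one by a flat map. For the trivial group this uses the Taylor polynomials of the map. The following lemma provides their equivariant replacement.

\begin{lemma}\label{taylor}
Let $f$ be an equivariant $C^p$ map on an invariant open set, and let $x_0$ be a point of that set. There are real numbers $c_{i\beta}$ such that
\[
 \sum_{i=1}^m\sum_{|\beta|\le p}c_{i\beta}\,\sigma^\beta q_i
\]
has the same $p$-jet as $f$ at $x_0$.
\end{lemma}

\begin{proof}
Definability plays no part here. Multiplying by an invariant $C^\infty$ bump function equal to $1$ near the orbit of $x_0$, we may suppose that $f$ is defined on $\R^n$. Approximate $f$ by polynomial maps, in the $C^p$ norm on a large ball about the origin, and average these over $G$. This exhibits the jet of $f$ at $x_0$ as a limit of jets of equivariant polynomial maps. Such jets form a linear subspace of a finite-dimensional space, so one of them equals the jet of $f$. Write the corresponding map as $\sum_i(a_i\circ\sigma)q_i$, and replace each polynomial $a_i$ by its Taylor polynomial of order $p$ at $\sigma(x_0)$.
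\end{proof}

\begin{proposition}\label{split}
Let $f$ be a definable equivariant $C^p$ map on an invariant definable open set $V$. Let $Z$ be a nonempty invariant definable set, closed in $V$. There are finitely many invariant definable open sets $T_j\subseteq V$ such that
\begin{enumerate}[(i)]
\item $\dim\sigma(Z\setminus\bigcup_jT_j)<\dim\sigma(Z)$;
\item on each $T_j$ there is a smooth $G$-regularizable map $P_j$ for which $f-P_j$ is $p$-flat on $Z\cap T_j$;
\item $Z\cap T_j$ has a quadratic equation in $T_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin by choosing the strata. Put $\Delta=\dist(\cdot,Z)^2$, and let $V_1$ be the set of points of $V$ near which $\Delta$ is $C^2$. This set is invariant, definable and open, so $V_1=\sigma^{-1}(V_1')$ with $V_1'$ definable and open.

By Lemma \ref{generic}, applied to the intersection of $Z$ with a small ball, every nonempty open subset of $Z$ contains a point near which $Z$ is a smooth submanifold. Such a point lies in $V_1$. Hence $Y=\sigma(Z)\cap V_1'$ is dense in $\sigma(Z)$, and
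\[
 \dim(\sigma(Z)\setminus Y)<\dim\sigma(Z).
\]
For $y\in Y$, use definable choice and Lemma \ref{taylor} to select a point $e(y)\in Z$ with $\sigma(e(y))=y$, together with
\[
 P_y=\sum_{i}\sum_{|\beta|\le p}c_{i\beta}(y)\,\sigma^\beta q_i
 \qquad\text{and}\qquad
 \rho_y=\sum_{|\beta|\le2}c'_\beta(y)\,\sigma^\beta ,
\]
such that $f-P_y$ is $p$-flat and $\Delta-\rho_y$ is $2$-flat at $e(y)$. Apply Lemma \ref{generic} to $Y$ and the functions $e$, $c_{i\beta}$, $c'_\beta$. For each resulting cell $C$ we will construct a set $T$ with $Z\cap T=\sigma^{-1}(C)$. This will give (i).

As $C$ is open in $Y$, Lemma \ref{charts}(ii) gives a definable open set $T'\subseteq V_1'$ with $T'\cap\sigma(Z)=C$, and a smooth definable retraction $\pi:T'\to C$. Put $S=\sigma^{-1}(C)=Z\cap\sigma^{-1}(T')$. On $\sigma^{-1}(T')$ define
\[
 P(x)=P_{\pi(\sigma(x))}(x),\qquad \rho(x)=\rho_{\pi(\sigma(x))}(x).
\]
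The functions $c_{i\beta}\circ\pi$ and $c'_\beta\circ\pi$ are smooth, hence regularizable by Theorem \ref{joins}(iii). So $P$ and $\rho$ are smooth and $G$-regularizable.

We claim that $f-P$ is $p$-flat on $S$. By equivariance it suffices to check this at $x_0=e(y_0)$, for $y_0\in C$. Let $x\to x_0$, and put $y=\pi(\sigma(x))$. The map $e\circ\pi\circ\sigma$ is smooth and fixes $x_0$, so $|x-e(y)|=O(|x-x_0|)$. Taylor's theorem at $e(y)$ gives, with a constant $K$,
\[
 |f(x)-P_y(x)|\le K\,|x-e(y)|^p\sup_{x'\in[e(y),x]}|f-P_y|_p(x').
\]
The function $(y,x')\mapsto|f-P_y|_p(x')$ is continuous and vanishes at $(y_0,x_0)$. Hence $f(x)-P(x)=o(|x-x_0|^p)$. As $f-P$ is $C^p$, this proves the claim.

The same argument shows that $\Delta-\rho$ is $2$-flat on $S$. Since $S$ is open in $Z$, we have $\Delta=\dist(\cdot,S)^2$ near each point of $S$, and Taylor's theorem gives $\rho=\Delta+o(\Delta)$ there. Let $T$ be the interior of
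\[
 \{x\in\sigma^{-1}(T'):\rho(x)\ge\Delta(x)/2\}.
\]
It is invariant and definable, and $Z\cap T=S$. As $Z$ is closed in $V$, we have $\Delta>0$ on $T\setminus S$. So $\rho$ is a quadratic equation for $S$ in $T$, and both (ii) and (iii) hold.
\end{proof}

\subsection{The approximation theorem}

We can now remove the strata one dimension at a time. We repeat the standing hypothesis in the statement.

\begin{theorem}\label{main}
Let $r\in\{\infty,\omega\}$, and fix an o-minimal expansion of the real field with $C^r$ cell decomposition. Let $p\ge0$ be an integer, $V\subseteq\R^n$ a definable open set, and $f:V\to\R^k$ a definable $C^p$ map.
\begin{enumerate}[(i)]
\item The map $f$ is regularizable.
\item For every positive continuous definable function $\eps$ on $V$, there is a definable $C^r$ map $g:V\to\R^k$ with $|g-f|_p<\eps$.
\item If a compact Lie group acts orthogonally on $\R^n$ and $\R^k$, with $V$ invariant and $f$ equivariant, then the regularization and the map $g$ can be chosen equivariant.
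\end{enumerate}
\end{theorem}

\begin{proof}
We work in the setting of (iii), which includes the trivial group. Consider the invariant definable sets $Z$, closed in $V$, such that $f$ is $G$-regularizable on $V\setminus Z$. One such set is $V$ itself. Choose one for which $\dim\sigma(Z)$ is least, and suppose that it is nonempty.

Take $T_j$ and $P_j$ as in Proposition \ref{split}. The map $f-P_j$ is $G$-regularizable on $T_j\setminus Z$ and $p$-flat on $Z\cap T_j$. By Lemma \ref{flat} it is $G$-regularizable on $T_j$, and therefore so is $f$. Taking a join, $f$ is $G$-regularizable on
\[
 (V\setminus Z)\cup\bigcup_jT_j=V\setminus Z',\qquad\text{where } Z'=Z\setminus\bigcup_jT_j.
\]
But $\dim\sigma(Z')<\dim\sigma(Z)$, contrary to the choice of $Z$. So $Z$ is empty and $f$ is $G$-regularizable. Proposition \ref{subst}(i) now provides $g$.
\end{proof}

\section{Applications}\label{apps}

Theorem \ref{main} converts constructions of finite differentiability into smooth ones. We give several examples. Recall that ``smooth'' may be read as ``analytic'' in $\R_{\rm an}$, $\R_{\exp}$ and $\R_{\rm an,exp}$.

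\subsection{Manifolds}

By a {\bf manifold} we mean a definable smooth submanifold $M$ of some $\R^n$. The nearest point map is a smooth definable retraction $\pi_M$ from a definable open neighbourhood of $M$ onto $M$. If $M$ is invariant, the neighbourhood can be chosen invariant, and $\pi_M$ is equivariant. For a $C^p$ map $f$ on $M$ and $x\in M$, we put $|f|_p(x)=|f\circ\pi_M|_p(x)$.

\begin{corollary}\label{manifolds}
Let $f:M\to M'$ be a definable equivariant $C^p$ map between invariant manifolds, and let $\eps$ be a positive continuous definable function on $M$. There is a smooth definable equivariant map $g:M\to M'$ with $|g-f|_p<\eps$.
\end{corollary}

\begin{proof}
Let $\tilde f=f\circ\pi_M$. For $h$ near $\tilde f$, the $p$-jet of $\pi_{M'}\circ h\circ\pi_M$ at $x\in M$ depends continuously and definably on $x$ and the $p$-jet of $h$ at $x$. For $h=\tilde f$ it is the jet of $\tilde f$. By Lemma \ref{nbhd}, there is a positive continuous definable $\delta$ on $M$ with the following property: if $|h-\tilde f|_p<\delta$ at all points of $M$, then $g=\pi_{M'}\circ h|_M$ is defined and $|g-f|_p<\eps$. Obtain $h$ from Theorem \ref{main}, with error $\delta\circ\pi_M$.
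\end{proof}

The next lemma is standard (compare \cite{Sh,Es}); we include a proof for convenience.

\begin{lemma}\label{open}
If $f:M\to M'$ is a definable $C^1$ diffeomorphism, there is a positive continuous definable $\eps$ on $M$ such that every $C^1$ map $g:M\to M'$ with $|g-f|_1<\eps$ is a diffeomorphism.
\end{lemma}

\begin{proof}
Let $O$ be the open neighbourhood of $M'$ on which $\|d\pi_{M'}\|<2$. For $x\in M'$, let $\delta(x)$ be the minimum of $1$ and the distance from $x$ to the complement of $O$. If $y\in M'$ and $|x-y|<\delta(x)$, then projecting the segment $[x,y]$ gives a path in $M'$ of length at most $2|x-y|$.

Write $h=g\circ f^{-1}=\mathrm{id}+v$, and choose $\eps$ so that $|v|<\delta/4$ and $\|dv\|<1/4$. Then $h$ is a local diffeomorphism which maps each component of $M'$ into itself. If $h(x)=h(y)$, then $|x-y|<\max(\delta(x),\delta(y))$, so
\[
 |x-y|=|v(x)-v(y)|\le\tfrac12|x-y|,
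\]
and $x=y$. Finally, $\delta(h(x))\le\frac54\delta(x)$ and $|h(x)-x|<1$, while the sets $\{x\in M':\delta(x)\ge c,\ |x|\le1/c\}$ are compact for $c>0$. So $h$ is proper, and therefore maps each component onto itself.
\end{proof}

\begin{corollary}
\begin{enumerate}[(i)]
\item If two invariant manifolds are related by a definable equivariant $C^1$ diffeomorphism, then they are related by a smooth one which is also definable and equivariant.
\item If $q:M\to\R^l$ is a surjective proper smooth definable submersion, there is a smooth definable diffeomorphism of the form $\langle g,q\rangle:M\to q^{-1}(0)\times\R^l$.
\end{enumerate}
\end{corollary}

\begin{proof}
\begin{enumerate}[(i)]
\item Combine Corollary \ref{manifolds}, Lemma \ref{open} and the inverse function theorem.
\item By Escribano's triviality theorem \cite{Es}, such a submersion has a definable $C^1$ trivialization $\langle f,q\rangle$. Approximate $f$ by a smooth definable map $g:M\to q^{-1}(0)$, and apply Lemma \ref{open} to $\langle g,q\rangle$.\qedhere
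\end{enumerate}
\end{proof}

This corollary needs only first derivatives, so for the trivial group and $r=\infty$ it also follows from \cite{Fi,VV}. The next applications use approximation of every order.

\subsection{Extension and distance}

Whitney's extension of a jet is analytic away from the closed set on which the jet is given \cite{Wh}. We can now obtain this feature definably. We also obtain the regularized distance of \cite[Theorem 1.1]{KPV}, which is stated there for semialgebraic sets.

\begin{corollary}
Let $E\subseteq\R^n$ be a nonempty closed definable set, let $d=\dist(\cdot,E)$, and let $p\ge1$.
\begin{enumerate}[(i)]
\item Every definable $C^p$ Whitney field on $E$ is the $p$-jet of a definable $C^p$ function on $\R^n$ which is smooth outside $E$.
\item For every $\kappa>0$ there are a smooth definable function $g$ on $\R^n\setminus E$ and a constant $K$ such that
\[
 |g-d|\le\kappa d\qquad\text{and}\qquad|\partial^\alpha g|\le Kd^{1-|\alpha|}\quad(1\le|\alpha|\le p).
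\]
\end{enumerate}
\end{corollary}

\begin{proof}
\begin{enumerate}[(i)]
\item By the theorem of Kurdyka and Paw{\l}ucki \cite{KP}, the field is the jet of a definable $C^p$ function $f$ on $\R^n$. Choose a smooth definable $g$ on $\R^n\setminus E$ with $|g-f|_p<d$. By Lemma \ref{zero}, $g-f$ extends to a $C^p$ function which is $p$-flat on $E$. Add this function to $f$.
\item By \cite[Theorem 1.3]{KPV}, which as noted there holds in every o-minimal structure on $\R$, some definable $C^p$ function $f$ satisfies these inequalities with $\kappa/2$ in place of $\kappa$. Approximate $f$ with error $\frac\kappa2\min_{0\le j\le p}d^{1-j}$.\qedhere
\end{enumerate}
\end{proof}

\section{Conclusion}

In an o-minimal structure on the real field, piecewise smoothness of the definable functions is enough to give global smooth approximation to every finite order, and piecewise analyticity gives analytic approximation. The gluing which partitions of unity normally provide is supplied by the joins of regularizable partial maps.

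Two questions suggest themselves. First, we have not shown that smooth cell decomposition is necessary, and it would be good to know exactly which structures satisfy Theorem \ref{main}. Second, Efroymson \cite{Ef} used approximation to extend Nash functions from a neighbourhood of a Nash set, without changing their values on that set. Our regularizations do not preserve values for $t\ne0$, so the corresponding extension problem for globally subanalytic functions would require a further idea.

\end{document}
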